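\documentclass[letterpaper,reqno,11pt]{article}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\pts}{\mathcal{P}}
\newcommand{\pairs}{\mathcal{G}}

\begin{document}

\title{Cell decompositions and B\'ar\'any's conjecture on empty triangles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A triangle spanned by a planar point set is empty if no point of the set lies in its interior. B\'ar\'any conjectured that every sufficiently large set in general position has arbitrarily many empty triangles with a common edge. We prove this conjecture: among any $n$ points in general position, some two are vertices of $\Omega(\log\log n/\log\log\log n)$ empty triangles. The proof extracts structure from a hypothetical counterexample by counting crossings inside the cells of a random cell decomposition of the dual arrangement. The same bound follows for empty simplices in every dimension.
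\end{abstract}

\section{Introduction}\label{introSection}

Let $\pts$ be a finite set of points in $\RR^2$ in general position, meaning that no three are collinear. A triangle with vertices in $\pts$ is \emph{empty} if its interior contains no point of $\pts$. The least possible number of empty triangles has long been known up to a constant factor \cite{BF,KM}.

\begin{thm}[B\'ar\'any--F\"uredi 1987, Katchalski--Meir 1988]\label{quadratic}
Every set of $n\geq 3$ points in general position spans $\gtrsim n^2$ empty triangles, and some such sets span $\lesssim n^2$ of them.
\end{thm}

Much less is known about how these triangles are distributed. The \emph{degree} of a pair of points of $\pts$ is the number of empty triangles having both as vertices, and $\deg \pts$ is the largest degree of a pair. By Theorem \ref{quadratic}, the average degree can stay bounded as $n$ grows.

\bigskip

{\bf Common edge problem} How small can $\deg\pts$ be for a set $\pts$ of $n$ points in general position?

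\bigskip

The following conjecture was publicized by Erd\H{o}s in 1992 \cite{E}. It is discussed in \cite{BK,BMR,FHPV} and in the problem book \cite{BMP}.

\begin{conjecture}[B\'ar\'any]\label{conj}
For every $k$, every sufficiently large set $\pts$ in general position has $\deg\pts>k$.
\end{conjecture}

B\'ar\'any and K\'arolyi \cite{BK} showed that $\deg\pts\geq 10$ for large $\pts$, and we know of no better general lower bound. In the other direction, a construction of B\'ar\'any and Valtr \cite{BV} has $\deg \pts\lesssim\sqrt n$. For random points in a convex body, B\'ar\'any, Marckert and Reitzner \cite{BMR} proved that the expected value of $\deg\pts$ is $\gtrsim n/\log n$, and Reitzner and Temesvari \cite{RT} removed the logarithm.

\bigskip

It helps to look first at an easy case, which we sketch here and prove as Lemma \ref{nearest}. Suppose that some point $b$ of $\pts$ sees other points in every direction, up to a small error $\eta$. Let $b'$ be the nearest neighbor of $b$, and look from $b$ directly away from $b'$. A point $c$ at angle $\theta$ from this direction may fail to form an empty triangle with $b$ and $b'$, because some point $d$ is in the way. But $d$ is no closer to $b$ than $b'$ is, and this forces the angle of $d$ to lie between $\theta$ and $2\theta$. So one point can block only boundedly many dyadic ranges of angles, and the pair $bb'$ has degree $\gtrsim\log(1/\eta)$.

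The trouble is that a large set need not have such a point. Points in convex position do not, and in Horton's sets \cite{H} the distances and angles involve wildly different scales. The hypothesis $\deg\pts\leq k$ depends only on the order type of $\pts$, while the easy case is a statement about actual angles. Most of our work goes into deriving the metric statement from the combinatorial one. The outcome is a proof of Conjecture \ref{conj}.

\begin{thm}\label{main}
There is an absolute constant $c>0$ such that, for all large $n$, every set $\pts$ of $n$ points in general position in the plane satisfies
$$\deg\pts\geq c\,\frac{\log\log n}{\log\log\log n}.$$
\end{thm}

We do not determine the true rate of growth, which lies between this bound and $\sqrt n$. Consequences for empty convex quadrilaterals and for empty simplices in $\RR^d$ appear as Corollaries \ref{quadrilaterals} and \ref{simplices}.

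Our strategy comes from the work of Katz and Silier \cite{KS} on extremal examples for the Szemer\'edi--Trotter theorem. They cut the plane by randomly chosen lines of the configuration, count crossings inside the resulting cells, and then describe the configuration by means of the bushes of lines through two well chosen points. We treat a set of small degree as an extremal example in the same spirit, although we use none of their theorems. Counting crossings inside cells shows that dual lines which come close to each other usually cross nearby (Theorem \ref{nearmiss}). This produces many pairs of points whose two bushes are interleaved at every scale (Theorem \ref{regularpairs}). Comparing the two bushes gives an inequality between actual slopes (Theorem \ref{twobush}), and from it we get a point that sees all directions after an affine change of coordinates (Theorem \ref{densedirections}).

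Several other ingredients are borrowed. Cell decompositions by random lines go back to Clarkson et al.\ \cite{CEGSW}, and Solymosi \cite{S} used cells to find local structure in dense arrangements. The sampling argument in Section \ref{cellSection} is that of Clarkson and Shor \cite{CS}, and the quantity it bounds is a relative of the vertically visible pairs of Pach and Sharir \cite{PS}. The only nonelementary result we quote is the zone theorem.

\section{Sets of small degree and their windows}\label{windowSection}

We write $A\lesssim B$ when $A\leq CB$ for an absolute constant $C$. Through Section \ref{directionSection}, we fix an integer $k\geq 2$ and a set $\pts$ of $n\geq 10$ points in general position with
$$\deg\pts\leq k .$$
Our aim is to bound $n$ in terms of $k$. A quantity written as $k^{O(1)}$ is at most a fixed power of $k$, whatever the value of $n$.

A small perturbation of $\pts$ does not change which triangles are empty. So we assume that the points $a=(x_a,y_a)$ have distinct $x$-coordinates and that no two of the segments they span are parallel. We write $t_{ab}$ for the slope of the segment $ab$.

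\begin{defn}[Dual lines and positions]
The \textbf{dual line} $\ell_a$ of $a\in\pts$ is the graph of the function $f_a(s)=y_a-x_as$. We call $s$ the \textbf{time} and $f_a(s)$ the \textbf{height}. The lines $\ell_a$ and $\ell_b$ cross at time $t_{ab}$. Number the crossings on $\ell_a$ from $1$ to $n-1$ in order of time. The number $\pi_a(b)$ given to the crossing with $\ell_b$ is its \textbf{position} on $\ell_a$.
\end{defn}

Equivalently, $\pi_a$ orders by slope the bush of lines that join $a$ to the other points. No two crossings occur at the same time. We will often identify a point with its dual line.

First we note that the bound on empty triangles extends to nearly empty ones.

\begin{lem}\label{nearlyempty}
For any distinct $a,b\in\pts$ and any $j\geq0$, there are at most $2k^{j+1}$ points $c\in\pts$ such that the triangle $abc$ has at most $j$ points of $\pts$ in its interior.
\end{lem}

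\begin{proof}
Let $N_j$ be the largest number of such points $c$ over all pairs $a,b$, so $N_0\leq k$. Suppose that $abc$ has between $1$ and $j$ interior points, and let $d$ be one closest to the line $ab$. Then $abd$ is empty, which leaves at most $k$ choices for $d$. The triangle $adc$ has at most $j-1$ interior points, which leaves at most $N_{j-1}$ choices for $c$. Thus $N_j\leq k+kN_{j-1}$, and $N_j\leq k+k^2+\dots+k^{j+1}\leq 2k^{j+1}$.
\end{proof}

To each crossing of the dual arrangement we now attach a few lines that pass close to it.

\begin{defn}[Window]
For each pair $\{a,b\}\subset\pts$, list the dual lines by their height at time $t_{ab}$. The only tie is between $\ell_a$ and $\ell_b$. Fix ten consecutive lines of this list that include $\ell_a$ and $\ell_b$. We call them the \textbf{window} of $\{a,b\}$, and we call $t_{ab}$ the time of the window.
\end{defn}

We regard the windows of different pairs as different, so there are $\binom n2\geq n^2/4$ windows. The next lemma is the only way in which the degree bound enters before the final step. It says that two lines cannot travel together through many windows.

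\begin{lem}\label{multiplicity}
Any two dual lines lie together in at most $\mu=8k^{16}$ windows.
\end{lem}

\begin{proof}
For fixed $s$, the height $f_p(s)$ is a nonconstant affine function of the point $p$. So a point inside a triangle has height strictly between the least and greatest heights of the vertices. If the vertices belong to one window, it follows that every interior point belongs to that window as well, and there are at most seven of them.

Now suppose $c$ and $d$ lie in the window of $\{a,b\}$. Each of $a$ and $b$ either equals $c$ or $d$, or forms with them a triangle having at most seven interior points. By Lemma \ref{nearlyempty}, both come from a set of at most $2k^8+2\leq 4k^8$ points that depends only on $c$ and $d$. This set has at most $8k^{16}$ pairs.
\end{proof}

\section{Random lines and crossings inside cells}\label{cellSection}

The lines of a window are close to one another at the time of the window. We would like them to cross one another nearby. In this section we show that this is the typical behavior. We begin by naming the pairs for which it fails.

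\begin{defn}[Near miss]
An ordered pair $(b,c)$ of distinct points is a \textbf{$D$-near miss} if there is a time $s$ with the following two properties. At most eight other dual lines meet the closed vertical segment joining $\ell_b$ to $\ell_c$ at time $s$. At least $D$ crossings on $\ell_b$ occur at times strictly between $s$ and $t_{bc}$.
\end{defn}

We first count the near misses inside one convex cell, in the case where no line comes between the two.

\begin{lem}\label{onecell}
Let $\Delta$ be an open convex set and let $\lambda$ be a family of $m$ dual lines meeting $\Delta$. Let $H$ be the set of ordered pairs $(b,c)$ from $\lambda$ such that $\ell_b$ and $\ell_c$ do not cross in $\Delta$, and such that at some time $s$ we have $f_b(s)<f_c(s)$, the closed vertical segment joining the two lines lies in $\Delta$, and no other line of $\lambda$ meets this segment. Then $|H|\leq 2m^{3/2}$.
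\end{lem}

\begin{proof}
Let $(b,c)\in H$, with witness $s$. The times at which $\ell_b$ is in $\Delta$ form an interval that contains $s$ but not $t_{bc}$, and the same holds for $\ell_c$. Therefore
\begin{equation}\label{ordered}
f_b<f_c \text{ at every time when at least one of } \ell_b,\ell_c \text{ is in } \Delta.
\end{equation}

We claim that for $b\neq b'$ there is at most one $c$ with $(b,c),(b',c)\in H$. Take such a $c$, and let $s$ and $s'$ be witnesses for the two pairs. At time $s$ the line $\ell_c$ is in $\Delta$, so $f_{b'}(s)<f_c(s)$ by \eqref{ordered}. Since $\ell_{b'}$ avoids the segment from $\ell_b$ to $\ell_c$, we get $f_{b'}(s)<f_b(s)$. In the same way $f_b(s')<f_{b'}(s')$. Hence $t_{bb'}$ lies between $s$ and $s'$.

Suppose that $c'\neq c$ also has $(b,c'),(b',c')\in H$. At time $s$ the line $\ell_b$ is in $\Delta$, so $f_{c'}(s)>f_b(s)$ by \eqref{ordered}, and therefore $f_{c'}(s)>f_c(s)$. Likewise $f_{c'}(s')>f_c(s')$. By linearity, $f_{c'}(t_{bb'})>f_c(t_{bb'})$. Exchanging the roles of $c$ and $c'$ gives the opposite inequality, and the claim follows.

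Let $d_c$ be the number of $b$ with $(b,c)\in H$. The claim gives $\sum_c d_c(d_c-1)\leq m^2$. By Cauchy--Schwarz, $|H|^2\leq m(m^2+|H|)$, so $|H|\leq m^{3/2}+m$.
\end{proof}

Our cells will be the open connected components of the complement of a random set of dual lines. To control how many lines pass through them we use the zone theorem \cite{CGL,EOS}.

\begin{thm}[Zone theorem]\label{zone}
Let $W$ be a finite set of lines in the plane and let $\ell$ be a line not in $W$. The cells of the arrangement of $W$ that meet $\ell$ have $\lesssim |W|$ edges in total.
\end{thm}

The following consequence is a sampled form of the bound on the sum of squares of cell complexities; compare \cite{AMS}.

\begin{lem}\label{moments}
Let $2\leq D\leq n$, and put each dual line into a set $W$ independently with probability $1/D$. For a cell $\Delta$ of the arrangement of $W$, let $m_\Delta$ be the number of dual lines meeting $\Delta$. Then
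$$\EE\sum_\Delta m_\Delta^{3/2}\lesssim \frac{n^2}{\sqrt D}.$$
\end{lem}

\begin{proof}
Lines of $W$ meet no cell, and every other line meets $|W|+1$ cells. Thus $\EE\sum_\Delta m_\Delta\leq 2n^2/D$. By Cauchy--Schwarz, it is enough to show that $\EE\sum_\Delta m_\Delta(m_\Delta-1)\lesssim n^2$.

Fix $b$. For a set $V$ of dual lines with $b\notin V$ and $c\in V$, let $z(c,V)$ count the edges on $\ell_c$ in the arrangement of $V$ that bound a cell met by $\ell_b$. Suppose $b,c\notin W$ and both lines meet a cell $\Delta$ of $W$. Then $\ell_c\cap\Delta$ is an edge of the arrangement of $W\cup\{c\}$, and $\ell_b$ meets one of the two cells into which this edge divides $\Delta$. So at most $z(c,W\cup\{c\})$ cells of $W$ meet both lines.

For a fixed set $V$ containing $c$, the event $W=V\setminus\{c\}$ is $D-1$ times as likely as the event $W=V$. The expected number of pairs $(c,\Delta)$ with $c\neq b$ and with $\Delta$ meeting both $\ell_b$ and $\ell_c$ is therefore at most
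$$D\;\EE\Big[\mathbf 1_{b\notin W}\sum_{c\in W}z(c,W)\Big]\lesssim D\,\EE|W|=n,$$
where we used Theorem \ref{zone}. Summing over $b$ finishes the proof.
\end{proof}

We can now bound the number of near misses in the whole arrangement.

\begin{thm}\label{nearmiss}
For every integer $D\geq16$, the number of $D$-near misses is $\lesssim n^2/\sqrt D$.
\end{thm}

\begin{proof}
We may assume $D\leq n$, since otherwise there are none. Independently, make each dual line a \emph{wall} with probability $1/D$, \emph{kept} with probability $1/2$, and \emph{discarded} otherwise. The last probability is at least $1/4$. Let $W$ be the set of walls. For each cell $\Delta$ of $W$, let $H_\Delta$ be the set given by Lemma \ref{onecell} for the kept lines meeting $\Delta$.

Fix a $D$-near miss $(b,c)$ and a witness $s$. Let $Z$ be the set of other lines meeting the vertical segment at time $s$, so $|Z|\leq 8$. At least $D-8\geq D/2$ lines outside $Z\cup\{b,c\}$ cross $\ell_b$ strictly between the times $s$ and $t_{bc}$. Consider the event that $b$ and $c$ are kept, all lines of $Z$ are discarded, and at least one of these crossing lines is a wall. Its probability is at least
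$$2^{-2}\cdot4^{-8}\cdot\big(1-(1-1/D)^{D/2}\big)\gtrsim 1.$$
When it occurs, the vertical segment lies in a single cell $\Delta$ and meets no other kept line. Moreover a wall separates $\Delta$ from the crossing of $\ell_b$ and $\ell_c$. So $(b,c)$ or $(c,b)$ belongs to $H_\Delta$.

It follows that the number of $D$-near misses is $\lesssim\EE\sum_\Delta|H_\Delta|$. Lemmas \ref{onecell} and \ref{moments} bound this by a constant times $n^2/\sqrt D$.
\end{proof}

Next we combine Theorem \ref{nearmiss} with Lemma \ref{multiplicity}. We find ten fixed groups of points, separated by vertical lines, such that very many windows take one line from each group and have all their crossings close together. For sets $S,S'\subset\pts$, we write $S<S'$ if every point of $S$ has smaller $x$-coordinate than every point of $S'$.

\begin{thm}\label{slabs}
There are a number $\delta\geq k^{-O(1)}$, an integer $2\leq L\leq k^{O(1)}$, subsets $S_1<S_2<\dots<S_{10}$ of $\pts$, and a set $\pairs\subset S_5\times S_{10}$ with $|\pairs|\geq\delta n^2$, such that the following hold for every $(b,c)\in\pairs$.
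\begin{enumerate}
\item For each $j\neq5$, some $e\in S_j$ has $|\pi_b(e)-\pi_b(c)|\leq L$.
\item For each $j\neq10$, some $e\in S_j$ has $|\pi_c(e)-\pi_c(b)|\leq L$.
\end{enumerate}
\end{thm}

\begin{proof}
Cut $\pts$ by vertical lines into $q=8\mu$ slabs, each containing at most $\lceil n/q\rceil$ points. At most $n^2/(2q)$ pairs lie in a common slab. By Lemma \ref{multiplicity}, at most $n^2/16$ windows contain such a pair. By Theorem \ref{nearmiss} and Lemma \ref{multiplicity}, we can choose an integer $16\leq D\lesssim\mu^2$ so that at most $n^2/16$ windows contain a $D$-near miss. Remove both kinds of windows. At least $n^2/8$ remain.

Let $b,c,e$ belong to a remaining window, with time $s$. At time $s$, only lines of the window can meet the vertical segment joining two of its lines. Since $(b,c)$ is not a $D$-near miss, fewer than $D$ crossings on $\ell_b$ lie strictly between $s$ and $t_{bc}$. The same is true for $s$ and $t_{be}$. Hence $|\pi_b(e)-\pi_b(c)|\leq 2D$.

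Each remaining window meets ten different slabs. By pigeonholing, there are slabs $S_1<\dots<S_{10}$ such that at least $n^2/(8q^{10})$ of these windows have one point in each $S_j$. Let $\pairs$ be the set of pairs in $S_5\times S_{10}$ that occur in those windows. One more use of Lemma \ref{multiplicity} gives the theorem, with $L=2D$ and $\delta=1/(8\mu q^{10})$.
\end{proof}

We keep $\delta$, $L$, $\pairs$ and $S_1,\dots,S_{10}$ fixed from now on.

\section{Comparing two bushes}\label{bushSection}

Theorem \ref{slabs} describes the crossings within $L$ positions of a pair in $\pairs$. We want information at all scales, with a constant that does not depend on the scale. For this we use a discrete form of the rising sun lemma of F.~Riesz.

\begin{lem}\label{risingsun}
Let $A\subset\{1,\dots,n\}$ and $\gamma>0$. For all but at most $2\gamma n$ elements $p\in A$, we have $|A\cap[p,p+u)|\geq\gamma u$ for every integer $1\leq u\leq n$. The same holds for the intervals $(p-u,p]$.
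\end{lem}

\begin{proof}
Take the least exceptional $p$, together with an interval $[p,p+u)$ for which the inequality fails. Repeat with the least exceptional element not yet covered, and so on. The chosen intervals are disjoint, cover all exceptional elements, and have total length at most $2n$. So they contain at most $2\gamma n$ elements of $A$. The second statement follows by reflection.
\end{proof}

Put
$$\gamma=\delta/8,\qquad \Lambda=\lceil 10L/\gamma\rceil\leq k^{O(1)}.$$

\begin{defn}[Regular pair]\label{regular}
A pair $(b,c)\in\pairs$ is \textbf{regular} if the following holds for every integer $v\geq1$ with $\Lambda v\leq n$. Start at the crossing of $\ell_b$ and $\ell_c$ and move in either direction along either line. Then the next $\Lambda v$ positions include more than $v$ crossings with lines of $S_j$. This is required for every $j\neq5$ when we move along $\ell_b$, and for every $j\neq10$ when we move along $\ell_c$.
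\end{defn}

Here positions outside $\{1,\dots,n-1\}$ are regarded as containing no crossing.

\begin{thm}\label{regularpairs}
There are at least $\delta n^2/2$ regular pairs.
\end{thm}

\begin{proof}
For $b\in S_5$ let $A_b=\{\pi_b(c):(b,c)\in\pairs\}$, and for $c\in S_{10}$ let $A_c=\{\pi_c(b):(b,c)\in\pairs\}$. Apply both parts of Lemma \ref{risingsun} to each of these sets, of which there are at most $n$. Remove from $\pairs$ every pair that gives an exceptional element. We remove at most $4\gamma n^2=\delta n^2/2$ pairs.

Let $(b,c)$ be a remaining pair. We check Definition \ref{regular} in the increasing direction along $\ell_b$, the other three cases being the same. Let $p=\pi_b(c)$ and $j\neq5$. Since $\Lambda\geq 2L$, the interval $[p,p+\Lambda v-L)$ contains at least $\gamma\Lambda v/2\geq5Lv$ elements of $A_b$. At most $L+1$ of them are $\leq p+L$. By Theorem \ref{slabs}, each of the others is within $L$ positions of a crossing with a line of $S_j$, and this crossing has position in $(p,p+\Lambda v)$. One crossing serves at most $2L+1$ elements. So the number of such crossings is at least
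$$\frac{5Lv-L-1}{2L+1}>v. \qedhere$$
\end{proof}

So far we have used only the order of the crossings. We now bring in the actual slopes. Fix a regular pair $(b,c)$. A third point $e$ lies on one line through $b$ and one line through $c$, and we record these two lines by
$$\sigma_b(e)=t_{be}-t_{bc},\qquad \sigma_c(e)=t_{ce}-t_{bc}.$$
We also record how far they are from the line $bc$ in the order of each bush:
$$\nu_b(e)=|\pi_b(e)-\pi_b(c)|,\qquad \nu_c(e)=|\pi_c(e)-\pi_c(b)|.$$
Both $(x_e-x_b)\sigma_b(e)$ and $(x_e-x_c)\sigma_c(e)$ equal the signed vertical distance from the line $bc$ to $e$. Therefore
\begin{equation}\label{transfer}
\sigma_c(e)=\psi(e)\,\sigma_b(e),\qquad\text{where }\ \psi(e)=\frac{x_e-x_b}{x_e-x_c}.
\end{equation}
To the left of $b$, the function $\psi$ is positive and decreasing in $x_e$. Between $b$ and $c$ it is negative, and $|\psi|$ is increasing. Hence, for any choice of points $e_j\in S_j$,
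\begin{equation}\label{monotone}
\psi(e_1)>\psi(e_2)>\psi(e_3)>\psi(e_4)>0>\psi(e_6)>\psi(e_7)>\psi(e_8)>\psi(e_9).
\end{equation}

The sets $S_1,S_4,S_6,S_9$ are there to show that the two bushes put the points of the other four sets in roughly the same place.

\begin{lem}\label{comparable}
Let $e\in S_2\cup S_3\cup S_7\cup S_8$. If $\Lambda\nu_b(e)\leq n$, then $\nu_c(e)\leq\Lambda\nu_b(e)$. If $\Lambda\nu_c(e)\leq n$, then $\nu_b(e)\leq\Lambda\nu_c(e)$.
\end{lem}

\begin{proof}
Let $G=S_1$ if $e\in S_2\cup S_3$, and $G=S_9$ otherwise. By \eqref{monotone}, every $g\in G$ has $0<\psi(e)/\psi(g)<1$. Put $v=\nu_b(e)$ and suppose that $\nu_c(e)>\Lambda v$. By regularity, more than $v$ lines $g\in G$ cross $\ell_c$ strictly between the times $t_{bc}$ and $t_{ce}$. For these we have $0<\sigma_c(g)/\sigma_c(e)<1$, so by \eqref{transfer}
$$\frac{\sigma_b(g)}{\sigma_b(e)}=\frac{\sigma_c(g)}{\sigma_c(e)}\cdot\frac{\psi(e)}{\psi(g)}\in(0,1).$$
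Thus they all cross $\ell_b$ strictly between $t_{bc}$ and $t_{be}$. But there are only $v-1$ such crossings, a contradiction.

For the second statement, take $G=S_4$ if $e\in S_2\cup S_3$, and $G=S_6$ otherwise. Then $0<\psi(g)/\psi(e)<1$ for all $g\in G$, and the same argument applies with $b$ and $c$ exchanged.
\end{proof}

We now pass from the bush at $b$ to the bush at $c$ and back again. If one step uses a point to the left of $b$ and the other uses a point between $b$ and $c$, then we return on the opposite side of the line $bc$. The round trip multiplies slope differences by a cross-ratio over which we have no control. However, doing the two steps in the other order inverts this cross-ratio, so one of the two orders loses nothing. This is why the next theorem needs no assumption on the spacing of the $x$-coordinates.

\begin{thm}[Two bush inequality]\label{twobush}
Let $(b,c)$ be a regular pair, let $p=\pi_b(c)$, and let $\tau(1)<\dots<\tau(n-1)$ be the times of the crossings on $\ell_b$. Let $u\geq1$ be an integer such that $1\leq p-\Lambda^4u$ and $p+\Lambda^4u\leq n-1$. Then
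$$\tau(p+u)-\tau(p)\leq\tau(p)-\tau(p-\Lambda^4u)$$
and
$$\tau(p)-\tau(p-u)\leq\tau(p+\Lambda^4u)-\tau(p).$$
\end{thm}

\begin{proof}
If $\min_{S_2}|\psi|\geq\max_{S_7}|\psi|$, let $E=S_2$ and $E'=S_7$. Otherwise \eqref{monotone} gives
$$\min_{S_8}|\psi|>\max_{S_7}|\psi|>\min_{S_2}|\psi|>\max_{S_3}|\psi|,$$
and we let $E=S_8$ and $E'=S_3$. In both cases
\begin{equation}\label{crossratio}
\frac{\psi(e)}{\psi(e')}\leq-1\qquad\text{for all } e\in E,\ e'\in E'.
\end{equation}

The hypothesis implies $\Lambda^4u\leq n$, which justifies each use of regularity and of Lemma \ref{comparable} below. By regularity along $\ell_b$, there is $e\in E$ with $\sigma_b(e)>0$ and $u<\nu_b(e)\leq\Lambda u$. Lemma \ref{comparable} gives $\nu_c(e)\leq\Lambda^2u$. By regularity along $\ell_c$, there is $e'\in E'$ such that $\sigma_c(e')$ has the same sign as $\sigma_c(e)$ and $\Lambda^2u<\nu_c(e')\leq\Lambda^3u$. In particular $\sigma_c(e')/\sigma_c(e)>1$. Lemma \ref{comparable} gives $\nu_b(e')\leq\Lambda^4u$.

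By \eqref{transfer} and \eqref{crossratio},
$$\frac{\sigma_b(e')}{\sigma_b(e)}=\frac{\sigma_c(e')}{\sigma_c(e)}\cdot\frac{\psi(e)}{\psi(e')}<-1.$$
So $\ell_{e'}$ crosses $\ell_b$ at a position in $[p-\Lambda^4u,p)$, and
$$\tau(p+u)-\tau(p)\leq\sigma_b(e)<-\sigma_b(e')\leq\tau(p)-\tau(p-\Lambda^4u).$$
For the second inequality, start instead from a point $e\in E$ with $\sigma_b(e)<0$.
\end{proof}

\section{A point that sees every direction}\label{directionSection}

Theorem \ref{twobush} says that a long gap between slopes on one side of a regular pair must be matched by an equally long stretch on the other side. If regular pairs occur all along part of a bush, we can repeat this many times, and no gap can take up much of the total. In this section we carry this out and then prove Theorem \ref{main}.

\begin{defn}
A point $b$ of a finite planar set \textbf{sees all directions up to $\eta$} if every ray from $b$ makes an angle at most $\eta$ with a ray from $b$ through another point of the set.
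\end{defn}

\begin{thm}\label{densedirections}
For every integer $m\geq1$ there is a number $n_0=n_0(k,m)$, with $\log\log n_0\lesssim m\log k$, such that the following holds. If $n\geq n_0$, then after an invertible linear transformation some point of $\pts$ sees all directions up to $3\cdot2^{-m/2}$.
\end{thm}

\begin{proof}
Set
$$K=2\Lambda^4+2,\qquad Q=18K^m,\qquad J=\lceil Q\log(8/\delta)\rceil,\qquad n_0=LQ^J,$$
where the logarithm is natural. Since $L$, $K$ and $1/\delta$ are at most $k^{O(1)}$, we have $\log\log n_0\lesssim m\log k$. By Theorem \ref{regularpairs}, there is a point $b\in S_5$ for which the set
$$A=\{\pi_b(c):(b,c)\text{ is regular}\}$$
has at least $\delta n/2$ elements. Let $\tau(i)$ be the time of the $i$th crossing on $\ell_b$.

\medskip

\textit{Finding blocks:} We use the standard fact that a set of positive density cannot be porous at every scale. Cover $\{1,\dots,n-1\}$ by consecutive intervals of $n_0$ integers, starting at $1$ and of total length at most $2n$. Divide each interval into $Q$ equal parts, and repeat until $J$ rounds have been done. The final intervals have length $L$. If every interval that we divide has a part disjoint from $A$, then
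$$|A|\leq2n(1-1/Q)^J\leq\delta n/4,$$
which is false. So there are $Q$ consecutive intervals of a common length $h\geq L$, each of which meets $A$. We call them \emph{blocks}. All of them except possibly the last lie in $\{1,\dots,n-1\}$.

A \emph{run} is a union of consecutive blocks. Let $Y$ be the run formed by the middle $6K^m$ blocks. For a run $X\subset Y$, define its \emph{span} to be $\|X\|=\tau(\max X)-\tau(\min X)$.

\medskip

\textit{Doubling the span:} Let $X$ be a run of $r$ blocks, and let $X'$ be a run of $Kr$ blocks that begins or ends with $X$. We claim that if $X'\subset Y$, then
\begin{equation}\label{doubling}
\|X'\|\geq2\|X\|.
\end{equation}
Suppose that $X'$ begins with $X$, the other case being symmetric. Choose $p\in A$ in the block just after $X$, and put $u=p-\min X<2rh$. Then $p+\Lambda^4u<\min X+Krh$, so $p+\Lambda^4u\in X'$. Also $p\in Y$ and
$$\Lambda^4u\leq(K-2)rh\leq(6K^m-2)h.$$
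Hence $p\pm\Lambda^4u$ both lie in blocks other than the first and last, and Theorem \ref{twobush} applies. It gives
$$\|X\|\leq\tau(p)-\tau(p-u)\leq\tau(p+\Lambda^4u)-\tau(p).$$
The sum of the last two expressions is at most $\|X'\|$. This proves \eqref{doubling}.

Now let $X\subset Y$ be any run of three blocks. In at least one of the two directions, $X$ extends to a run of $3K^m$ blocks inside $Y$. Applying \eqref{doubling} $m$ times in that direction, we obtain
\begin{equation}\label{smallspan}
\|X\|\leq2^{-m}\|Y\|.
\end{equation}

\medskip

\textit{Changing coordinates:} Let $I=[\tau(\min Y),\tau(\max Y)]$, an interval of length $\|Y\|$. Every $s\in I$ lies between $\tau(\min X)$ and $\tau(\max X)$ for some run $X\subset Y$ of three blocks. The middle block of $X$ meets $A$, and $h\geq L$. So by Theorem \ref{slabs}, the run $X$ contains the position of a crossing with a line of $S_1$, and of one with a line of $S_{10}$. By \eqref{smallspan}, there are therefore points $e\in S_1$ and $e'\in S_{10}$ such that $t_{be}$ and $t_{be'}$ are both within $2^{-m}\|Y\|$ of $s$.

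Let $T=2^{m/2}$ and let $s_0$ be the midpoint of $I$. The linear map
$$(x,y)\mapsto\Big(x,\ \frac{2T}{\|Y\|}\,(y-s_0x)\Big)$$
carries the slopes in $I$ onto $[-T,T]$. The points of $S_1$ stay to the left of $b$ and those of $S_{10}$ stay to the right. In the new coordinates, every slope in $[-T,T]$ is within $2T\cdot2^{-m}=2/T$ of the slope from $b$ to a point on its left, and also of the slope from $b$ to a point on its right. The arctangent is $1$-Lipschitz, and every ray makes an angle at most $1/T$ with a ray whose slope is in $[-T,T]$. So $b$ sees all directions up to $3/T$.
\end{proof}

It remains to prove the easy case described in the introduction.

\begin{lem}\label{nearest}
Suppose that a point $b$ of a finite set in general position sees all directions up to $\eta>0$, where $2\eta\cdot8^k\leq1$. Let $b'$ be a nearest neighbor of $b$ in the set. Then the pair $bb'$ has degree at least $k+1$.
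\end{lem}

\begin{proof}
Fix one open side of the line $bb'$. For a point $c$ on that side, let $\theta(c)=\pi-\angle b'bc$ be the exterior angle of the triangle $bb'c$ at $b$, so that
$$\theta(c)=\angle bb'c+\angle bcb'.$$
Given such a point $c$ of the set, let $d$ be a point of the set in the closed triangle $bb'c$, other than $b$ and $b'$, that is closest to the line $bb'$. Then $bb'd$ is empty. Since $d$ lies in the triangle $bb'c$, we have $\theta(d)\geq\theta(c)$ and $\angle bb'd\leq\angle bb'c<\theta(c)$. Since $|bd|\geq|bb'|$, we have $\angle bdb'\leq\angle bb'd$. Together these give
$$\theta(c)\leq\theta(d)\leq2\,\angle bb'd<2\theta(c).$$

For $j=0,1,\dots,k$, put $\theta_j=2\eta\cdot8^j\leq1$. By hypothesis there is a point $c_j$ of the set on the chosen side with $\theta_j/2\leq\theta(c_j)\leq3\theta_j/2$. The corresponding point $d_j$ has $\theta(d_j)\in[\theta_j/2,3\theta_j)$. These intervals are disjoint, so the empty triangles $bb'd_0,\dots,bb'd_k$ are distinct.
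\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $k=\max(\deg\pts,2)$, perturb $\pts$ as in Section \ref{windowSection}, and put $m=6k+6$. Suppose that $n\geq n_0(k,m)$. By Theorem \ref{densedirections}, after a linear transformation some point sees all directions up to $\eta=3\cdot2^{-3k-3}$. The transformation does not change which triangles are empty, and $2\eta\cdot8^k=3/4$. So Lemma \ref{nearest} gives $\deg\pts\geq k+1$, a contradiction.

Hence $n<n_0(k,6k+6)$, and $\log\log n\lesssim k\log k$. For large $n$ this forces $k=\deg\pts$ and $k\gtrsim\log\log n/\log\log\log n$.
\end{proof}

\section{Empty quadrilaterals and empty simplices}\label{consequenceSection}

We finish with two consequences of Theorem \ref{main}. Let $g(n)$ be the least value of $\deg\pts$ over all sets of $n$ points in general position in the plane, so that $g(n)\gtrsim\log\log n/\log\log\log n$ for large $n$. The first consequence concerns convex quadrilaterals with vertices in $\pts$ and no point of $\pts$ inside.

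\begin{cor}\label{quadrilaterals}
Among any $n$ points in general position in the plane, some two span a common side of at least $g(n)/2-1$ empty convex quadrilaterals.
\end{cor}

\begin{proof}
Choose a pair $ab$ and a side of the line $ab$ containing at least $g(n)/2$ empty triangles with base $ab$. For a point $p$ on that side, let $\alpha(p)=\angle bap$ and $\beta(p)=\angle abp$. One point lies inside the triangle formed by $a$, $b$ and another point exactly when both of its angles are smaller. So the apexes of the empty triangles are the minimal points for this partial order. If we list them by increasing $\alpha$, then $\beta$ decreases.

Let $c$ and $d$ be consecutive in the list. They are incomparable, so $a,b,c,d$ form a convex quadrilateral with side $ab$. A point of the set inside it would have $\alpha<\alpha(d)$ and $\beta<\beta(c)$. Some minimal point would then satisfy the same two inequalities, and it would come strictly between $c$ and $d$ in the list. Hence the quadrilateral is empty.
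\end{proof}

A set in $\RR^d$ is in general position if no $d+1$ of its points lie on a hyperplane. Empty $d$-simplices are defined as in the plane. The largest number of them sharing a facet was studied for random sets in \cite{RT}. For arbitrary sets, the problem reduces to the plane by projection.

\begin{cor}\label{simplices}
Let $d\geq2$ and $n\geq d+1$. Among any $n$ points in general position in $\RR^d$, some $d$ span a common facet of at least $g(n-d+2)$ empty simplices.
\end{cor}

\begin{proof}
We use induction on $d$, the case $d=2$ being the definition of $g$. For $d\geq3$, let $v$ be a vertex of the convex hull. Project the other points from $v$ onto a hyperplane that strictly separates them from $v$. The images are $n-1$ distinct points in general position in that hyperplane. If the images of $p_1,\dots,p_d$ span an empty $(d-1)$-simplex, then $v,p_1,\dots,p_d$ span an empty $d$-simplex, since an interior point would project to an interior point. By induction, some $d-1$ images are vertices of at least $g(n-d+2)$ empty $(d-1)$-simplices. Their preimages, together with $v$, span the required facet.
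\end{proof}

\end{document}
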